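# An accelerated proximal quasi-Newton method that is optimal for every spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We minimize $f+g$, where both functions are convex and the curvature of $f$ is bounded by an unknown matrix $A$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_d$. We give an accelerated proximal method with BFGS updates that, starting within distance $R$ of a minimizer, reaches accuracy
$$\frac{R^2}{k^2}\,\max_{1\le j\le d}\big(e^{-k}\lambda_1\cdots\lambda_j\big)^{1/j}$$
with $O(k)$ gradient evaluations. For every $A$ this number is optimal up to an absolute constant, even among randomized methods that know $A$. In particular, the method is never worse than Nesterov's rate, and it attains the dimension-free rate $O(\operatorname{tr}(A)R^2/k^3)$. No Lipschitz continuity of the Hessian is assumed. A variant with the iteration cost of ordinary BFGS attains $O(\operatorname{tr}(A)R^2/k^{5/2})$.

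## 1. Introduction

Consider
$$\min_{x\in\mathbb R^d}F(x)=f(x)+g(x),$$
where $g$ is proper, closed and convex, and $f:\mathbb R^d\to\mathbb R$ is convex and differentiable. Write $\|s\|_A^2=s^\top As$. For $A\succeq0$, call $f$ **$A$-smooth** if
$$f(y)\le f(x)+\langle\nabla f(x),y-x\rangle+\tfrac12\|y-x\|_A^2\qquad\text{for all }x,y.$$
For twice differentiable $f$, this means $\nabla^2f\preceq A$. The usual $L$-smoothness is the case $A=LI$.

We are given $x_0$, $\varepsilon>0$ and $R>0$ such that some minimizer $x_*$ satisfies $\|x_*-x_0\|\le R$. Put $F_*=F(x_*)$. An *$\varepsilon$-solution* is a point with $F(x)-F_*\le\varepsilon$. An *oracle call* returns $f(x)$ and $\nabla f(x)$. As in other proximal quasi-Newton methods, $g$ is handled through its values and the *scaled proximal step*
$$p_H(y)=\arg\min_u\Big\{\langle\nabla f(y),u\rangle+g(u)+\tfrac12\|u-y\|_H^2\Big\},\qquad H\succ0 .$$

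Ghanbari and Scheinberg [1] asked whether such steps can be usefully accelerated when $H$ is learned from gradients. They proved an $O(1/k^2)$ rate under a monotonicity condition on the matrices $H$, which quasi-Newton updates need not satisfy, and left the design of a more effective scheme open. The underlying question is how much learned curvature can improve on Nesterov's method. We answer this question up to absolute constants in the oracle model.

### 1.1 Best previous results

**General methods.** Accelerated proximal gradient methods have error $O(\lambda_1R^2/k^2)$ [2, 3]. Cutting-plane methods need $O(d\log(1/\varepsilon))$ calls [4, 5].

**Quasi-Newton methods.** For $g=0$ and a Lipschitz Hessian, Jiang and Mokhtari [6] proved the rate $O(\min\{k^{-2},\sqrt{d\log k}\,k^{-5/2}\})$. Mokhtari and Patitucci [7] improved it to $O(\min\{k^{-2},dk^{-3}\})$. Unless a sparsity pattern is supplied, these rates beat Nesterov's only after about $d$ iterations. As noted in [7], in the dense convex case they do not beat the better of acceleration and cutting planes by more than logarithmic factors.

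**Spectral bounds.** On strongly convex quadratics, conjugate gradients pay only one iteration for each outlying large eigenvalue [8]. Liu et al. [9] gave spectrum-adaptive methods and lower bounds for quadratics. For nonquadratic convex functions with a Lipschitz Hessian of bounded trace, they obtained $\tilde O(\varepsilon^{-3/7})$ calls. Their trace bound is pointwise, so their class and ours are incomparable; both contain logistic regression. Gladin [10] gave a cutting-plane method that adapts to gradients lying near an unknown low-dimensional subspace.

**Known geometry.** Martínez-Rubio et al. [11] and Loginov et al. [12] obtained the rate $\tilde O(k^{-3})$ for smooth functions on the $\ell_1$ ball. The Gaussian-width argument of [12] appears to extend to a rate $\tilde O(\operatorname{tr}(A)R^2/k^3)$ when $A$ is known.

### 1.2 New results

Let $\log_+=\max\{0,\log\}$, and define
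$$S(t)=\sum_{i=1}^d\log_+\frac{\lambda_i}{t},\qquad N_*=\min\Big\{N\in\{1,2,\dots\}:\ S\Big(\frac{\varepsilon N^2}{R^2}\Big)\le N\Big\}.$$
We have $S(t)\le k$ if and only if $t\ge\Lambda_k:=\max_j(e^{-k}\lambda_1\cdots\lambda_j)^{1/j}$. So $N_*$ is the least $k$ with $R^2\Lambda_k/k^2\le\varepsilon$.

**Theorem 1 (upper bound).** There is a deterministic method whose only parameters are $x_0,R,\varepsilon$ with the following property. For every $A$ such that $f$ is $A$-smooth, it returns an $\varepsilon$-solution after at most $9000\,N_*$ oracle calls. The work per call is at most one scaled proximal step, one evaluation of $g$, and $O(dN_*)+\operatorname{poly}(N_*)$ arithmetic operations.

**Theorem 2 (lower bound).** Fix any $d,A,R,\varepsilon$, and let $g=0$. Suppose a randomized method, which may know $A$, makes at most $k$ oracle calls. Suppose also that it returns an $\varepsilon$-solution with probability at least $1/2$ for every convex $A$-smooth $f$ with a minimizer within distance $R$ of $x_0$. Then $k\ge N_*/320-2$.

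Thus the minimax complexity is of order $N_*$ for every spectrum, and one method attains it for all spectra. Here are some consequences.

1. **Nesterov's bound.** Since $S(\lambda_1)=0$, we have $N_*\le1+\sqrt{\lambda_1R^2/\varepsilon}$.

2. **A cubic rate.** Since $S(t)\le\operatorname{tr}(A)/t$, we have $N_*\le1+(\operatorname{tr}(A)R^2/\varepsilon)^{1/3}$. The test problem of [1] is $\ell_1$-regularized logistic regression. With $m$ data vectors $\|a_i\|\le1$, one may take $A=\frac1{4m}\sum_ia_ia_i^\top$, which has trace at most $1/4$. The rate is then $O(R^2/k^3)$ for every such data set, in every dimension.

3. **Power laws.** If $\lambda_i\le Li^{-a}$ with $a>0$, then $j!\ge(j/e)^j$ gives $\Lambda_k\le L(a/k)^a$. The rate is $O_a(LR^2/k^{2+a})$.

4. **Outliers cost only an additive term.** For every $r$ with $\lambda_{r+1}>0$,
$$N_*\le1+r\log\frac{\lambda_1}{\lambda_{r+1}}+\sqrt{\frac{\lambda_{r+1}R^2}{\varepsilon}} .$$
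This extends the behaviour of conjugate gradients to nonquadratic composite problems. By Theorem 2, the logarithm cannot be removed in general.

5. **Strong convexity.** If $F$ is $\mu$-strongly convex, a run with $\varepsilon=\mu R^2/8$ halves the distance bound $R$. Each halving costs $O\big(1+r\log(\lambda_1/\lambda_{r+1})+\sqrt{\lambda_{r+1}/\mu}\big)$ calls, for the best $r$.

6. **The classical class.** For $A=LI$ and $\varepsilon\le LR^2$, solving $d\log(LR^2/(\varepsilon N^2))=N$ gives $N_*\asymp d\log\big(1+\sqrt{LR^2/\varepsilon}\,/d\big)$, uniformly in $d$ and $\varepsilon$.

The method of Theorem 1 solves an auxiliary convex program at each iteration, of size independent of $d$. This program can be dropped at some cost in the rate.

**Theorem 3 (low-rank updates only).** There is a deterministic method with parameters $x_0,R,\varepsilon$ that, whenever $f$ is $A$-smooth, returns an $\varepsilon$-solution after
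$$k=O\Big(1+\min\big\{(\lambda_1R^2/\varepsilon)^{1/2},\ (\operatorname{tr}(A)R^2/\varepsilon)^{2/5}\big\}\Big)$$
oracle calls. The work per call is at most one scaled proximal step, one evaluation of $g$, and $O(d\min\{k,d\})$ arithmetic operations.

All results assume exact oracles, exact proximal steps and real arithmetic. The constants are not optimized, and we make no claim about practical performance.

### 1.3 The idea

The analysis in [1] measures the distance to $x_*$ in the current metric $H$, which is why $H$ must be monotone there. Our potential does not involve $H$. Each proximal step has one of three outcomes:

- The quadratic model fails, and a BFGS update at least doubles $\det H$.
- The objective decreases at the accelerated rate.
- We obtain a halfspace that contains $(x_*,F_*)$ with a large margin.

Momentum points toward the center of an ellipsoid inscribed in these halfspaces. The ellipsoid is chosen by relative entropy instead of volume, so directions of low curvature cost nothing.

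The dichotomy between descent and margin is the intuition behind linear coupling [13]. Trace and determinant estimates for BFGS go back to Powell and to Byrd and Nocedal [14]. Lemma 3 is a regularized form of the argument for the method of inscribed ellipsoids [5], with an objective also used in confidence-weighted learning [15]. Bubeck and Lee [16] combined first-order methods, quasi-Newton steps and centers of localization sets, and reported empirical gains.

## 2. Learning the metric

Fix a scale $\eta>0$ and a budget $b>0$. We maintain matrices $H$ and $\bar H$, both initially $\eta I$. Put $\mathcal L=\log\det(\bar H/\eta)$.

> **Step$(y)$.**
>
> 1. Compute $p=p_H(y)$ and $s=p-y$.
> 2. If $f(p)\le f(y)+\langle\nabla f(y),s\rangle+\frac12\|s\|_H^2$, return $p$ and $v=-Hs$.
> 3. Otherwise put $w=4(\nabla f(p)-\nabla f(y))$ and update
> $$H\leftarrow H-\frac{Hss^\top H}{s^\top Hs}+\frac{ww^\top}{s^\top w},\qquad\bar H\leftarrow\bar H+\frac{ww^\top}{s^\top w}.$$
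> If $\mathcal L>2b$, *abort*. Otherwise go to 1.

The update of $H$ is the BFGS update for the pair $(s,w)$. Both matrices persist from one call of Step to the next.

The first lemma is standard [3, 1].

**Lemma 1.** If Step$(y)$ returns $(p,v)$, then for all $u$,
$$F(u)\ge F(p)+\langle v,u-y\rangle+\tfrac12\|v\|_{H^{-1}}^2. \tag{1}$$

*Proof.* Optimality of $p$ gives $v-\nabla f(y)\in\partial g(p)$. Convexity of $f$ and $g$, followed by the test in line 2, gives
$$F(u)\ge f(y)+\langle\nabla f(y),s\rangle+g(p)+\langle v,u-p\rangle\ge F(p)-\tfrac12\|s\|_H^2+\langle v,u-p\rangle .$$
Finally, $\langle v,y-p\rangle=\|s\|_H^2=\|v\|_{H^{-1}}^2$. ∎

We use two consequences. Taking $u=x_*$ and completing the square gives
$$F(p)-F_*\le\tfrac12\|y-x_*\|_H^2. \tag{2}$$
If $y=(1-\alpha)x+\alpha z$ with $\alpha\in(0,1]$, combining (1) at $u=x$ and at $u=x_*$ gives
$$\alpha\langle v,z-x_*\rangle\ge F(p)-(1-\alpha)F(x)-\alpha F_*+\tfrac12\|v\|_{H^{-1}}^2. \tag{3}$$

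We also use concavity of $\log\det$: for $X,Y\succ0$,
$$\log\det X\le\log\det Y+\operatorname{tr}(Y^{-1}X)-d. \tag{4}$$

**Lemma 2.** After $m$ updates, $0\prec H\preceq\bar H$ and $m\log2\le\mathcal L$. If $f$ is $A$-smooth, then $\mathcal L\le2S(\eta/12)$.

*Proof.* When the test fails, convexity gives
$$\langle\nabla f(p)-\nabla f(y),s\rangle\ge f(p)-f(y)-\langle\nabla f(y),s\rangle>\tfrac12s^\top Hs .$$
So $s^\top w>2s^\top Hs>0$. The BFGS update therefore preserves positive definiteness, and it multiplies $\det H$ by $s^\top w/s^\top Hs>2$. By induction $H\preceq\bar H$. Hence $m\log2\le\log\det(H/\eta)\le\mathcal L$.

Let $Y$ have the eigenvectors of $A$ and the eigenvalues $\max\{1,12\lambda_i/\eta\}$. Then $\log\det Y=S(\eta/12)$ and $\operatorname{tr}Y^{-1}\le d$. Moreover, $f$ is $\hat A$-smooth for $\hat A=\eta Y/12$. The standard cocoercivity inequality, in the norm of $\hat A$, says that
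$$\|\nabla f(p)-\nabla f(y)\|_{\hat A^{-1}}^2\le\langle\nabla f(p)-\nabla f(y),s\rangle .$$
Thus every update satisfies $w^\top Y^{-1}w/(\eta\,s^\top w)\le1/3$. Applying (4) with $X=\bar H/\eta$, we get
$$\mathcal L\le S(\eta/12)+\frac m3\le S(\eta/12)+\frac{\mathcal L}{3\log2}\le S(\eta/12)+\frac{\mathcal L}2 .\qquad∎$$

So a run with budget $b$ makes at most $3b+1$ updates, and it cannot abort if $S(\eta/12)\le b$.

## 3. Regularized inscribed ellipsoids

For $\Sigma\succ0$, write $E=(c,\Sigma)$ for the ellipsoid $\{c+\Sigma^{1/2}u:\|u\|\le1\}\subset\mathbb R^n$. It lies in the halfspace $\{\langle a,\cdot\rangle\le\beta\}$ if and only if $\langle a,c\rangle+\|a\|_\Sigma\le\beta$.

Given a reference ellipsoid $(c_\circ,\Sigma_\circ)$, define
$$\mathrm{KL}(E)=\tfrac12\Big[\|c-c_\circ\|_{\Sigma_\circ^{-1}}^2+\operatorname{tr}(\Sigma_\circ^{-1}\Sigma)-n-\log\det(\Sigma_\circ^{-1}\Sigma)\Big]\ge0 .$$
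This is the relative entropy between the corresponding Gaussian distributions.

**Lemma 3 (stability).** Let $K$ be a polyhedron, and let $h\ge0$ be a convex function on $K$. Put $\Psi(E)=\mathrm{KL}(E)+h(c)$ and $\Psi_*=\inf_{E\subset K}\Psi(E)$. Suppose that $E_j=(c_j,\Sigma_j)\subset K$ and $\Psi(E_j)\le\Psi_*+\frac1{50}$ for $j=0,1$. Then
$$|\langle a,c_1-c_0\rangle|\le\tfrac12\|a\|_{\Sigma_1}\qquad\text{for all }a.$$

*Proof.* By an affine change of variables, assume $c_\circ=0$ and $\Sigma_\circ=I$. By simultaneous diagonalization, write $\Sigma_j=TP_j^2T^\top$ with $T$ invertible and $P_0,P_1$ positive diagonal. Put
$$c=\frac{c_0+c_1}2,\quad\delta=\frac{c_1-c_0}2,\quad\Sigma_g=TP_0P_1T^\top,\quad\Sigma_m=T\Big(\frac{P_0+P_1}2\Big)^2T^\top .$$

We first show that $(c,\Sigma_m)$ and $(c,\Sigma_g+\delta\delta^\top)$ lie in $K$. Take an inequality $\langle a,\cdot\rangle\le\beta$ defining $K$. Its slacks $\sigma_j=\beta-\langle a,c_j\rangle$ satisfy $\sigma_j\ge\|P_jT^\top a\|$, and its slack at $c$ is $\sigma=(\sigma_0+\sigma_1)/2$. The triangle inequality gives $\sigma\ge\|a\|_{\Sigma_m}$. Cauchy–Schwarz gives
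$$\sigma^2=\sigma_0\sigma_1+\langle a,\delta\rangle^2\ge a^\top(\Sigma_g+\delta\delta^\top)a .$$
This proves both inclusions.

Next we bound $\Psi$ at these two ellipsoids. Both $\Sigma_g$ and $\Sigma_m$ are $\preceq(\Sigma_0+\Sigma_1)/2$. Also,
$$\log\det\Sigma_g=\tfrac12(\log\det\Sigma_0+\log\det\Sigma_1),\qquad\|c\|^2+\|\delta\|^2=\tfrac12(\|c_0\|^2+\|c_1\|^2).$$
Let $\bar\Psi=(\Psi(E_0)+\Psi(E_1))/2$ and $\rho_i=(P_0)_{ii}/(P_1)_{ii}$. Using convexity of $h$, we obtain
$$\Psi_*\le\Psi(c,\Sigma_g+\delta\delta^\top)\le\bar\Psi-\tfrac12\log(1+\delta^\top\Sigma_g^{-1}\delta),$$
$$\Psi_*\le\Psi(c,\Sigma_m)\le\bar\Psi-\tfrac12\sum_i\log\frac{(1+\rho_i)^2}{4\rho_i}.$$

Now $\bar\Psi\le\Psi_*+\frac1{50}$ and $e^{1/25}<\frac{25}{24}$. The first line gives $\delta^\top\Sigma_g^{-1}\delta\le\frac1{24}$. In the second line every summand is nonnegative, so $(1+\rho_i)^2/(4\rho_i)\le\frac{25}{24}$ for each $i$. Hence $\rho_i\le\frac32$ and $\Sigma_g\preceq\frac32\Sigma_1$. Therefore
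$$\langle a,\delta\rangle^2\le\tfrac1{24}\|a\|_{\Sigma_g}^2\le\tfrac1{16}\|a\|_{\Sigma_1}^2 .\qquad∎$$

## 4. Proof of Theorem 1

### 4.1 The method

The method executes Run$(N)$ for $N=1,2,4,\dots$, each time from scratch, until a run returns without aborting. The parameters of Run$(N)$ are
$$\eta=\frac{12\varepsilon N^2}{R^2},\qquad b=N,\qquad D=\varepsilon N,\qquad W=6\varepsilon N^2e^{2N}.$$

The run first calls Step$(x_0)$. It sets $x$ to the returned point and records $F_1=F(x)$.

It then localizes the pair $(x_*,F_*)$ in the space of pairs $(u,t)\in\mathbb R^d\times\mathbb R$. The reference ellipsoid is
$$c_\circ=(x_0,F_1),\qquad\Sigma_\circ=\operatorname{diag}\Big(\frac{D}{2\eta}I,\ W^2\Big).$$
For the current $x$, let $K$ be the intersection of $\{t\le F(x)-\varepsilon/2\}$ with all cuts added so far. For an ellipsoid $E\subset K$ with center $(z,\ell)$, define
$$\Psi(E)=\mathrm{KL}(E)+\frac{D}{F(x)-\ell},\qquad\Psi_*=\inf_{E\subset K}\Psi(E)\in[0,\infty].$$

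> **Main loop of Run$(N)$.**
>
> 1. Either establish that $\Psi_*>21N$ and **return** $x$, or find $E\subset K$ with $\Psi(E)\le\min\{\Psi_*+\frac1{50},\,22N\}$. Let $(z,\ell)$ be the center of $E$.
> 2. Put $G=F(x)-\ell$ and $\alpha=G/(G+D)$. Compute $(p,v)=\text{Step}\big((1-\alpha)x+\alpha z\big)$.
> 3. If $F(p)-\ell\le\dfrac{2GD}{G+2D}$, set $x\leftarrow p$ (a *descent*). Otherwise add the *cut*
> $$\{(u,t):\langle v,u-z\rangle\le t-\ell\}.$$
> Go to 1.

At least one alternative in line 1 is always available. Since $(z,\ell)\in K$, we have $G\ge\varepsilon/2$. A descent decreases $F(x)$, because $2GD/(G+2D)<G$.

### 4.2 Every iteration makes progress

**Lemma 4.** Each completed iteration increases $\Psi_*$ by at least $\frac1{50}$.

*Proof.* Let primes denote objects after the iteration. Then $K'\subset K$, and $\Psi'\ge\Psi$ on ellipsoids in $K'$. Suppose that some $E'=(c',\Sigma')\subset K'$ has $\Psi'(E')\le\Psi_*+\frac1{50}$. Then Lemma 3 applies to $E$ and $E'$, with the old $K$ and $\Psi$. We derive a contradiction in both cases.

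*Cut.* The cut has normal $a=(v,-1)\neq0$, and its boundary passes through the center $c$ of $E$. Since $E'$ lies in the cut, $\langle a,c-c'\rangle\ge\|a\|_{\Sigma'}>0$. This contradicts Lemma 3.

*Descent.* Let $\ell'$ be the last coordinate of $c'$, and let $r$ be the half-width of $E'$ in that coordinate. Lemma 3 gives $|\ell-\ell'|\le r/2$. The inclusion $E'\subset K'$ gives $\ell'+r<F(p)$. Thus $G'=F(p)-\ell$ satisfies
$$|\ell-\ell'|\le r/2<G'<G .$$
It follows that $F(p)-\ell'\le2G'$ and $F(x)-\ell'\le2G$. The descent test says $1/G'\ge1/G+1/(2D)$. Therefore
$$\Psi'(E')-\Psi(E')=\frac{D(G-G')}{(F(p)-\ell')(F(x)-\ell')}\ge\frac D4\Big(\frac1{G'}-\frac1G\Big)\ge\frac18 .$$
Since $\Psi(E')\ge\Psi_*$, this contradicts the choice of $E'$. ∎

### 4.3 The stopping rule is correct

**Lemma 5.** If the run has not aborted and $F(x)-F_*>\varepsilon$, then $\Psi_*\le21N$.

*Proof.* With the current $\bar H$, consider the ellipsoid
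$$E_*=\big((x_*,F_*),\ \Sigma_*\big),\qquad\Sigma_*=\operatorname{diag}\Big(\frac D2\bar H^{-1},\ \frac{\varepsilon^2}{36}\Big).$$

We first show that $E_*\subset K$. It lies in $\{t\le F(x)-\varepsilon/2\}$ because $F(x)-F_*>\varepsilon$.

Now take any cut, together with the values of $z,\ell,G,\alpha,p,v,H$ in the iteration that added it. The descent test failed, and $(1-\alpha)G=GD/(G+D)$. Hence
$$F(p)-\ell-(1-\alpha)G>\frac{G^2D}{(G+D)(G+2D)}\ge\frac{\alpha^2D}2 .$$
The slack of the cut at $(x_*,F_*)$ is $\sigma=F_*-\ell+\langle v,z-x_*\rangle$. By (3),
$$\alpha\sigma\ge F(p)-\ell-(1-\alpha)G+\tfrac12\|v\|_{H^{-1}}^2,\qquad\text{so}\qquad\sigma\ge\frac{\alpha D}2+\frac{\|v\|_{H^{-1}}^2}{2\alpha}.$$
We have $\alpha D=(1/G+1/D)^{-1}\ge\varepsilon/3$. We also have $H\preceq\bar H$, since $\bar H$ only increases. Therefore
$$\sigma^2\ge\frac{(\alpha D)^2}4+\frac D2\|v\|_{H^{-1}}^2\ge\frac{\varepsilon^2}{36}+\frac D2\|v\|_{\bar H^{-1}}^2=\|(v,-1)\|_{\Sigma_*}^2 .$$
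So $E_*$ lies in the cut, and $E_*\subset K$.

It remains to bound $\Psi(E_*)$. Since $\bar H\succeq\eta I$ and $\mathcal L\le2N$, we have $\bar H\preceq\eta e^{2N}I$. Thus (2) gives $0\le F_1-F_*\le W$. Also $D/(2\eta)=R^2/(24N)$ and $\Sigma_*\preceq\Sigma_\circ$. Consequently
$$\mathrm{KL}(E_*)\le12N+\frac12+\frac{\mathcal L}2+\log\frac{6W}\varepsilon\le15N+\frac12+\log(36N^2)\le20N .$$
Finally, $D/(F(x)-F_*)\le N$. ∎

### 4.4 Oracle calls

By Lemma 5, any returned point is an $\varepsilon$-solution.

Line 2 is reached only when $\Psi_*\le22N$. By Lemma 4, this happens at most $1100N+1$ times. Each call of Step uses at most two oracle calls, plus one for each matrix update. Run$(N)$ therefore uses at most
$$2(1100N+2)+3N+1\le2208N$$
oracle calls.

If $N\ge N_*$, then $S(\eta/12)=S(\varepsilon N^2/R^2)\le N$, so the run does not abort, by Lemma 2. The values of $N$ that are tried thus sum to less than $4N_*$. The total number of calls is less than $9000N_*$.

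### 4.5 Arithmetic cost

The matrices $H$, $\bar H$ and their inverses are multiples of $I$ plus $O(N)$ rank-one terms. Updating them and $\mathcal L$ costs $O(dN)$.

For line 1, use coordinates in which $c_\circ=0$ and $\Sigma_\circ=I$. Let $U$ be the span of the normals defining $K$. It has dimension $O(N)$, and an orthonormal basis can be updated in $O(dN)$ operations per cut.

Replace $c$ by its projection onto $U$, and replace $\Sigma$ by $\Sigma_{UU}\oplus I_{U^\perp}$. This preserves feasibility and $\ell$. It does not increase $\mathrm{KL}$, by Fischer's determinant inequality. So line 1 is a problem on $U$, of size independent of $d$.

In the variables $c$ and $B=\Sigma^{1/2}$, this problem is convex. Its constraints have the form $\langle a,c\rangle+\|Ba\|\le\beta$. Up to a constant, its objective is
$$\tfrac12\|c\|^2+\tfrac12\|B\|_F^2-\log\det B+\frac{D}{F(x)-\ell}.$$
Where $\Psi\le22N$, we have $\|c\|=O(\sqrt N)$, and the eigenvalues of $B$ lie between $e^{-O(N)}$ and $O(\sqrt N)$. The last term of the objective is $e^{O(N)}$-Lipschitz on $K$.

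Suppose $\Psi_*\le21.5N$. Shrinking a nearly optimal $B$ by a factor $1-1/\operatorname{poly}(N)$ then gives a ball of radius $e^{-O(N)}$ consisting of feasible $\frac1{50}$-optimal points. The ellipsoid method [17] therefore finds a $\frac1{50}$-optimal point in $\operatorname{poly}(N)$ operations.

Run the ellipsoid method for this many operations. If the best value found is at most $21N+\frac1{50}$, then $\Psi_*\le21.5N$, so the best point is a valid $E$. Otherwise $\Psi_*>21N$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

The construction combines nested scales [4], smoothed maxima of signed coordinates [18], and random shifts, which are also used in [12].

Assume $x_0=0$ and $A=\operatorname{diag}(\lambda_i)$. Let $J=\lfloor(N_*-1)/20\rfloor$. If $J=0$ there is nothing to prove, so assume $J\ge1$. Put $\theta=\varepsilon(20J)^2/R^2$. Since $20J<N_*$, we have $S(\theta)>20J$.

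### 5.1 A random function

For each *level* $m\ge0$, define
$$I_m=\{i\le\min(J,d):\lambda_i\ge1600^m\theta\},$$
$$\rho_m=40^m\sqrt{100J\varepsilon},\qquad\kappa_m=\frac{20^m\rho_0}{24J},\qquad\gamma_m=\frac{\kappa_m\rho_m}{4J}.$$
Let $M$ be the largest $m$ with $I_m\neq\emptyset$. We use only the levels $0,\dots,M$.

A *cell* is a pair $(m,i)$ with $i\in I_m$. There are at least $J$ cells. This is clear if $|I_0|=J$. Otherwise $I_0$ contains every $i$ with $\lambda_i\ge\theta$, so there are at least $S(\theta)/\log1600\ge J$ cells.

Give each cell an independent uniform *label* $(s_{m,i},o_{m,i})\in\{\pm1\}\times\{0,\dots,J-1\}$. We work in the coordinates $w_i=\sqrt{\lambda_i}\,x_i$, for $i\in I_0$. Define centers by
$$c_M=0,\qquad c_{m-1}=c_m-\rho_m\sum_{i\in I_m}s_{m,i}e_i\quad(0\le m\le M).$$

The cell $(m,i)$ has $2J$ *candidates*, one for each possible label $(s,o)$. They are the affine functions
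$$q(w)=\kappa_m\big(\tfrac12\rho_m+s(w-c_m)_i\big)-o\gamma_m .$$
The candidate with the cell's actual label is called *true*. Level $m$ also has the *walls*
$$q(w)=\kappa_m\big(\pm(w-c_m)_i-\tfrac32\rho_m\big),\qquad i\in I_0 .$$

Let $Q$ be the family of all true candidates and all walls. Write $\gamma_q=\gamma_m$ for a member $q$ of level $m$. Define
$$f(x)=\varphi(w)=\min_{\tau\ge0}\Big\{\tau+\sum_{q\in Q}\frac{(q(w)-\tau)_+^2}{2\gamma_q}\Big\}. \tag{5}$$

**Convexity and smoothness.** The expression in braces is jointly convex in $(w,\tau)$, so $\varphi$ is convex. For fixed $\tau$, the expression is separable in $w$, and each coordinate occurs in at most three terms per level. Its curvature in each coordinate is therefore at most
$$\sum_m\frac{3\kappa_m^2}{\gamma_m}=12J\sum_m\frac{\kappa_m}{\rho_m}\le1 .$$
Fixing $\tau$ at its optimal value $\tau(w)$ gives a quadratic upper bound on $\varphi$, with curvature $1$, that is tight at $w$. Hence $\varphi$ is differentiable, $f$ is $A$-smooth, and
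$$\nabla\varphi(w)=\sum_{q\in Q}\frac{(q(w)-\tau(w))_+}{\gamma_q}\nabla q .$$

**The minimizer.** Let $w_*=c_{-1}$. Since $\|w_*-c_{m-1}\|_\infty\le\rho_m/39$ for each $m$, every member of $Q$ is nonpositive at $w_*$. So $\varphi(w_*)=0=\min\varphi$.

The condition $\lambda_i\ge1600^m\theta$ is equivalent to $\rho_m\le\frac R2\sqrt{\lambda_i/J}$. Thus $|(w_*)_i|\le R\sqrt{\lambda_i/J}$. Since $|I_0|\le J$, the corresponding point $x_*$, with zeros outside $I_0$, has norm at most $R$.

### 5.2 Locality

The minimizer $\tau(w)$ in (5) is the least $\tau\ge0$ with $\sum_q(q(w)-\tau)_+/\gamma_q\le1$. In particular,
$$\varphi(w)\ge\tau(w)\ge q(w)-\gamma_q\qquad\text{for all }q\in Q. \tag{6}$$

Call a candidate $q$ of level $m$ *eligible* at $w$ if $q(w)-\gamma_m\ge\kappa_m\rho_m/4$. Every cell has at least $J$ eligible candidates, because all those with $s(w-c_m)_i\ge0$ are eligible.

**Lemma 6.** Suppose a true candidate $\hat q$ of level $m$ is eligible at $w$. Then $\varphi(w)>\varepsilon$. Moreover, $\varphi(w)$ and $\nabla\varphi(w)$ are determined by the subfamily $Q'$ consisting of:

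- all members of $Q$ at levels above $m$;
- the walls of level $m$;
- the true candidates $q$ of level $m$ with $q(w)>\hat q(w)-\gamma_m$.

*Proof.* By (6), $\varphi(w)\ge\kappa_0\rho_0/4=100\varepsilon/96>\varepsilon$.

Let $\tau'$ be the minimizer in (5) for the family $Q'$, and let $r=\|w-c_m\|_\infty$. Applying (6) to $Q'$ gives $\tau'\ge\hat q(w)-\gamma_m$. Using the walls as well, we get
$$\tau'\ge\kappa_m\max\{\tfrac14\rho_m,\ r-\tfrac74\rho_m\}\ge\frac{\kappa_m}{20}(r+2\rho_m).$$
The last inequality follows by treating $r\le2\rho_m$ and $r>2\rho_m$ separately.

For $m'<m$ we have $\|c_{m'}-c_m\|_\infty\le\frac{40}{39}\rho_m$. So each member of level $m'$ has value at most $\kappa_{m-1}(r+2\rho_m)\le\tau'$ at $w$.

Thus every omitted member has $q(w)\le\tau'$. Restoring these members changes neither the minimizer $\tau'$, nor the value, nor the gradient. ∎

### 5.3 Each query reveals little

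By averaging, it suffices to consider a deterministic method run on the random function. We treat its output as query number $k+1$.

We simulate the oracle using *probes*. A probe asks whether a given cell has a given label, and we never make a probe whose answer is already known. The simulation has a current level $m$, initially $M$. All labels above level $m$ are known, so $c_m$ is known. A query $w$ is processed as follows.

1. Scan the eligible candidates of level $m$ in decreasing order of $q(w)$, probing as needed, until a true one is met.
2. If none is true, disclose all labels of level $m$ and decrease $m$ by one. If $m<0$, the whole function is known. Otherwise return to 1.
3. If a true candidate $\hat q$ is met, also probe all candidates of level $m$ whose values at $w$ lie in $(\hat q(w)-\gamma_m,\hat q(w)]$. Answer the query using Lemma 6.

Given the history, each unknown label is uniform on the values not yet excluded. So each probe succeeds with conditional probability at least $1/(2J)$. Scanning stops no later than the first success. Hence the scans for one query make at most $2J$ probes in expectation, over all levels together.

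Candidates with the same cell and the same sign have values spaced by $\gamma_m$. So item 3 makes at most two probes per cell, and at most $2J$ in total. Altogether, a query causes at most $4J$ probes in expectation.

Give a cell *score* $1$ if its label is known. Otherwise give it score $\min\{1,j/J\}$, where $j$ is the number of times it has been probed. If $j<J$, the next probe of this cell succeeds with probability at most $1/J$. So each probe increases the total score by at most $2/J$ in conditional expectation.

When a level is disclosed, each of its cells either has a known label or has had at least $J$ failed probes. Disclosure therefore does not change the score. It follows that the expected total score after $k+1$ queries is at most $8(k+1)$.

By Lemma 6, the output can be an $\varepsilon$-solution only if all levels have been disclosed once it is processed. The total score is then at least $J$. By Markov's inequality, the success probability is at most $8(k+1)/J$. If it is at least $1/2$, then
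$$k\ge\frac J{16}-1\ge\frac{N_*}{320}-2 .\qquad∎$$

## 6. Proof of Theorem 3

We replace the inscribed ellipsoid by a rank-one update, similar to those in the ellipsoid method and the online Newton step [19].

**A phase.** Given $x$ with $F(x)-F_*\le2\Delta$, a phase produces a point with error at most $\Delta$. It tries $N=1,2,4,\dots$ until the following run finishes without aborting. Set
$$\eta=\frac{12\Delta N^2}{R^2},\quad b=\sqrt N,\quad\alpha=\frac1N,\quad\sigma=\frac R{\sqrt{12N}},\quad\gamma=\frac1{16},\quad\beta=\frac{\gamma}{\sqrt{24N}}.$$
Start with $\xi=0$, $M=I$ and $H=\bar H=\eta I$.

> 1. Put $z=x_0+\sigma\xi$ and $(p,v)=\text{Step}((1-\alpha)x+\alpha z)$. If $v=0$, return $p$, which is optimal by (1).
> 2. If $F(p)\le F(x)-\alpha\Delta/2$, set $x\leftarrow p$. Otherwise make a *cut*: put $a=v/\|v\|_{M^{-1}}$ and update, in this order,
> $$\xi\leftarrow\xi-\gamma M^{-1}a,\qquad M\leftarrow M+\beta aa^\top .$$
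> 3. If $T=1536N$ cuts have been made, return $x$. Otherwise go to 1.

The point $x$ changes at most $4N$ times, so a run makes $O(N)$ oracle calls.

**Correctness.** Suppose that a run makes $T$ cuts and ends with $F(x)-F_*>\Delta$. Let $Y=\bar H/\eta$ at the end of the run, so that $Y\succeq I$ and $\log\det Y\le2\sqrt N$. Put $\xi_*=(x_*-x_0)/\sigma$.

At every cut, (3) gives
$$\alpha\langle v,z-x_*\rangle\ge\tfrac12\alpha\Delta+\tfrac12\|v\|_{H^{-1}}^2\ge\sqrt{\alpha\Delta}\,\|v\|_{H^{-1}} .$$
Since $\sigma^2=\Delta/(\alpha\eta)$ and $H\preceq\eta Y$, the margin $\nu=\langle a,\xi-\xi_*\rangle$ satisfies $\nu\ge\|a\|_{Y^{-1}}$.

Let $V=\|\xi-\xi_*\|_M^2$. Initially $V\le12N$. Since $\|a\|_{M^{-1}}=1$, we have $0\le\nu\le\sqrt V$. If $V\le24N$, then $\beta\nu\le\gamma$, and a cut changes $V$ to
$$V-2\gamma\nu+\gamma^2+\beta(\nu-\gamma)^2\le V-\gamma\nu+2\gamma^2 .$$
As $2\gamma^2T=12N$, induction shows that $V\le24N$ throughout. Summing over the cuts gives $\sum\nu\le24N/\gamma=T/4$. Hence the number $T'$ of cuts with $\|a\|_{Y^{-1}}\le\frac12$ is at least $T/2$.

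Let $M'=I+\beta\sum aa^\top$, where the sum is over these $T'$ cuts. Each partial sum is dominated by the matrix $M$ at the same time. So each term multiplies the determinant by at least $1+\beta$. By (4),
$$\tfrac34\beta T'\le T'\log(1+\beta)\le\log\det M'\le2\sqrt N+\tfrac14\beta T' .$$
Thus $\beta T'\le4\sqrt N$. But $\beta T'\ge768N\beta=2\sqrt{24N}$, a contradiction.

**Cost.** By Lemma 2, a run does not abort if $S(\Delta N^2/R^2)\le\sqrt N$. This holds when $N^2\ge\lambda_1R^2/\Delta$, and also when $N^{5/2}\ge\operatorname{tr}(A)R^2/\Delta$. A phase therefore uses
$$O\Big(1+\min\big\{(\lambda_1R^2/\Delta)^{1/2},\ (\operatorname{tr}(A)R^2/\Delta)^{2/5}\big\}\Big)$$
oracle calls.

To initialize, compute $p_{LI}(x_0)$ for $L=\varepsilon/R^2,\,2\varepsilon/R^2,\,4\varepsilon/R^2,\dots$ until the test in line 2 of Step holds. The final $L$ is at most $\max\{\varepsilon/R^2,2\lambda_1\}$. By (2), the resulting point has error at most $LR^2/2$. Then run phases with $\Delta=LR^2,\,LR^2/2,\dots,\varepsilon$.

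The phase costs form a geometric series, plus $O(1+\log_+(\lambda_1R^2/\varepsilon))$. The initialization costs the same logarithmic amount. Since $\lambda_1\le\operatorname{tr}A$, this term is absorbed in the stated bound.

All matrices and their inverses change by updates of rank at most two. Storing them as lists of updates, or as dense matrices once $k>d$, costs $O(d\min\{k,d\})$ operations per call. ∎

It remains open whether the optimal bound of Theorem 1 can be attained with the iteration cost of Theorem 3.
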